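\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\LL}{\mathcal L}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\Av}{\mathcal S}
\newcommand{\MM}{\mathcal M}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sums}{\sideset{}{^*}\sum}

\begin{document}
\title[Joint moments of Dirichlet $L$-functions]{Joint moments of a Dirichlet $L$-function and its derivative at the fourth and sixth power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hughes conjectured that the joint moments of Hardy's function and its derivative are governed by those of the characteristic polynomial of a random unitary matrix. The latter have since been evaluated in terms of the trace in the Cauchy ensemble. Assuming the Riemann hypothesis for $L$-functions of degree one and two, we prove the conjecture for the family of primitive Dirichlet characters of conductor about $Q$, at the level of the fourth and sixth moments and for every admissible real exponent of the derivative. The limiting trace distribution is shown to be the weighted value distribution of the logarithmic derivative on the critical line. We also obtain the fourth and sixth moments of $L'$ at the zeros, as predicted by Hughes, Keating and O'Connell, and those of $L$ at its relative maxima.
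\end{abstract}
\maketitle

\section{Introduction}
\subsection{The joint moments and statement of their large $Q$ form}
For $U\in U(N)$, let $V_U(\theta)$ be the characteristic polynomial at $e^{i\theta}$, multiplied by the phase which makes it real. Following on from Keating and Snaith \cite{KS}, Hughes \cite{Hu} introduced the Haar averages
\begin{equation}\label{cue}
\mathcal F(k,h)=\lim_{N\to\infty}N^{-k^2-2h}\int_{U(N)}|V_U(0)|^{2k-2h}|V_U'(0)|^{2h}\,dU,\qquad -\tfrac12<h<k+\tfrac12 .
\end{equation}
His purpose was to predict the mean of $|Z|^{2k-2h}|Z'|^{2h}$, where $Z$ is the Hardy function of $\zeta(s)$. The prediction is that up to height $T$ this mean is asymptotic to $\mathcal F(k,h)(\log T)^{k^2+2h}$ times an Euler product depending only on $k$.

The random matrix side is now well understood. Put
\begin{equation}\label{Phi}
\mathcal I_\nu(x)=\sum_{n\ge0}\frac{x^n}{n!\,(n+\nu)!},\qquad
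\Phi_k(\tau)=\det\big[\mathcal I_{k+i-j}(2\tau)\big]_{i,j=1}^k=\sum_{n\ge0}c_{k,n}\tau^n .
\end{equation}
For $k$ a positive integer, and building on \cite{CRS,Wi,AKW}, it was shown by Assiotis, Bedert, Gunes and Soor \cite{ABGS}, and by Forrester \cite{Fo} as the case $\beta=2$ of a result for the circular $\beta$-ensemble, that
\begin{equation}\label{F}
\mathcal F(k,h)=\frac{2^{-2h}}{\cos\pi h}\sum_{n\ge0}c_{k,n}(-2h)_n .
\end{equation}
Here $(x)_n=x(x+1)\cdots(x+n-1)$, and half integer $h$ is understood as a limit.

Much less is known about the arithmetic side. The classical cases are $k=1,2$ with $h$ an integer (see \cite{Co}) and, under the Riemann hypothesis, $(k,h)=(1,\frac12)$, due to Conrey and Ghosh \cite{CG}. Bounds are given in \cite{Cu,DP}. For the family of all primitive Dirichlet characters of conductor about $Q$, the sixth and eighth moments, corresponding to $h=0$, have been evaluated \cite{CIS,CL,CLMR1,CLMR2}. These works rest on the integrand being a polynomial in $L$-functions. To our knowledge no asymptotic formula with $k\ge2$ and $h$ not an integer has been obtained for $\zeta(s)$ or for any family over $\mathbb Q$. Our aim is to prove such formulas for $k=2,3$ and all $h$.

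For $\chi$ primitive, let $Z_\chi(t)$ be its Hardy function, which is smooth and real with $|Z_\chi(t)|=|L(\frac12+it,\chi)|$. With $*$ restricting to primitive characters, we use the average with the weights of the large sieve,
\[
\langle f\rangle_Q=\sum_{Q<q\le2Q}\frac q{\varphi(q)}\sums_{\chi\bmod q}f(\chi)\bigg/\sum_{Q<q\le2Q}\frac q{\varphi(q)}\sums_{\chi\bmod q}1 .
\]
The arithmetic factor is $\mathfrak a_k=R_k/R_0$, where, with $d_k$ the $k$-fold divisor function,
\begin{equation}\label{Rk}
R_k=\prod_p\Big(1-\frac1p\Big)^{k^2}\bigg(\Big(1-\frac1p\Big)\sum_{\nu\ge0}\frac{d_k(p^\nu)^2}{p^\nu}+\frac1p-\frac1{p^2}-\frac1{p^3}\bigg).
\end{equation}
This is the usual factor for a single modulus $q$, averaged with the above weights.

By GRH we mean the Riemann hypothesis for Dirichlet $L$-functions and for the $L$-functions of holomorphic and Maass cuspidal newforms on the groups $\Gamma_0(\ell)$. The Ramanujan and Selberg conjectures are not assumed. Throughout, $I$ is a fixed bounded interval of length $|I|>0$.

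\begin{theorem}\label{T1}
Assume GRH. Let $k=2$ or $3$, and let $-\frac12<h<k+\frac12$. As $Q\to\infty$,
\begin{equation}\label{main}
\Big\langle\frac1{|I|}\int_I|Z_\chi(t)|^{2k-2h}|Z_\chi'(t)|^{2h}\,dt\Big\rangle_Q\sim\mathfrak a_k\,\mathcal F(k,h)\,(\log Q)^{k^2+2h}.
\end{equation}
\end{theorem}

\begin{remark}
1.~The range of $h$ is the full range in (\ref{cue}). Outside it, a simple zero of $Z_\chi$ or of $Z_\chi'$ makes the integral diverge.\\
2.~For $k=2$ one has \cite{ABGS}
\[
\mathcal F(2,h)=\frac{2^{-2h}}{12\cos\pi h}\,{}_2F_2\big(\tfrac52,-2h;4,5;8\big).
\]
For $h=0$ we recover the familiar constants $\Phi_2(0)=2/4!$ and $\Phi_3(0)=42/9!$.\\
3.~The average over $q$ is essential to the proof, which does not apply to $\zeta(s)$ itself. The reason for stopping at $k=3$ is given in \S\ref{S13}.
\end{remark}

\subsection{Relationship to the trace in the Cauchy ensemble and consequences}
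The Cauchy ensemble has probability density proportional to $\prod_j(1+x_j^2)^{-N-k}\prod_{i<j}(x_i-x_j)^2$ on $\mathbb R^N$. Let $\mathbf X(k)$ be the limit in law of $N^{-1}\sum_jx_j$. For $k$ a positive integer we know from \cite{ABGS,Fo} that $\mathbf X(k)$ has a density, and that
\begin{equation}\label{cf}
\mathbb E\,e^{i\tau\mathbf X(k)}=e^{-|\tau|}\frac{\Phi_k(|\tau|)}{\Phi_k(0)},\qquad
\mathcal F(k,h)=2^{-2h}\Phi_k(0)\,\mathbb E|\mathbf X(k)|^{2h}.
\end{equation}
Theorem \ref{T1} is a consequence of this same law being attained by
\[
X_\chi(t)=\frac2{\log Q}\,\frac{Z_\chi'(t)}{Z_\chi(t)} .
\]

\begin{theorem}\label{T2}
Assume GRH and let $k=2$ or $3$. Let $f$ be continuous on $\mathbb R\setminus\{0\}$, with $f(x)\ll|x|^{-\nu}+|x|^{2k+\nu}$ for some $0\le\nu<1$. Then
\[
\lim_{Q\to\infty}\frac1{(\log Q)^{k^2}}\Big\langle\frac1{|I|}\int_I|L(\tfrac12+it,\chi)|^{2k}f(X_\chi(t))\,dt\Big\rangle_Q=\mathfrak a_k\Phi_k(0)\,\mathbb Ef(\mathbf X(k)).
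\]
\end{theorem}

The unweighted case $k=0$ corresponds to the Cauchy law. For this see Aizenman and Warzel \cite{AW} and, for $\zeta(s)$, Najnudel and Nikeghbali \cite{NN}.

The tail of $X_\chi$ is carried by the zeros $\frac12+i\gamma$ of $L(s,\chi)$, and the case $h=\frac12$ of (\ref{main}) measures the total variation of $Z_\chi^{2k}$. This leads to two discrete moment formulas.

\begin{theorem}\label{T3}
Assume GRH, and write $\mathcal N=|I|(\log Q)/2\pi$ for the asymptotic number of zeros with $\gamma\in I$. Then
\begin{equation}\label{hko}
\Big\langle\frac1{\mathcal N}\sum_{\gamma\in I}|L'(\tfrac12+i\gamma,\chi)|^{2k}\Big\rangle_Q\sim
\begin{cases}\dfrac{42}{9!}\,\mathfrak a_2(\log Q)^{8},&k=2,\\[3mm]
\dfrac{24024}{16!}\,\mathfrak a_3(\log Q)^{15},&k=3.\end{cases}
\end{equation}
With $t^*$ running over the relative maxima of $|L(\frac12+it,\chi)|$, we also have for $k=2,3$
\begin{equation}\label{ext}
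\Big\langle\frac1{\mathcal N}\sum_{t^*\in I}|L(\tfrac12+it^*,\chi)|^{2k}\Big\rangle_Q\sim2\pi k\,\mathfrak a_k\,\mathcal F(k,\tfrac12)(\log Q)^{k^2}.
\end{equation}
\end{theorem}

The rational numbers in (\ref{hko}) equal $G(k+2)^2/G(2k+3)$, with $G$ the Barnes function, as conjectured by Hughes, Keating and O'Connell \cite{HKO}. For $\zeta(s)$ the case $k=1$ is due to Gonek \cite{Go}. For $k=2$ Ng \cite{Ng} obtained the order of magnitude, and we know of no previous asymptotic formula with $k\ge2$ for a family over $\mathbb Q$. At $k=1$ the factor $2\pi k\mathcal F(k,\frac12)$ in (\ref{ext}) is the constant $(e^2-5)/2$ of \cite{CG}.

\subsection{Overview of the strategy of Winn and Forrester, and its arithmetic modification}\label{S13}
In \cite{Wi,Fo} the moments are reached through the characteristic function of the trace. When $k$ is an integer this is an exponential times a polynomial, which in \cite{Fo} is seen by closing contours in a half plane. We proceed similarly, with the height $t$ as the variable of integration. Under GRH, $-iX_\chi$ is the boundary value of a function of positive real part, a property exploited in \cite{CG,AW}. Hence $Z_\chi^{2k}e^{i\tau X_\chi}$ continues to the right of the critical line for $\tau>0$. There it is essentially
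\[
e^{-\tau}\,\bar\epsilon_\chi^{\,k}\,q^{k(s-1/2)}L(s,\chi)^{2k}\exp\Big(-\frac{2\tau}{\log Q}\frac{L'}L(s,\chi)\Big),
\]
where $\epsilon_\chi$ is the root number. Integrating over $t$ leaves a character sum of length $q^k$ with multiplicative coefficients, twisted by $\bar\epsilon_\chi^{\,k}$.

The difficulty is to average this sum. It involves primes as large as $Q^k$, whereas the asymptotic large sieve used in \cite{CIS} needs lengths below $Q^2$. We instead keep exactly two powers of the root number. The average over $\chi$ is then a Kloosterman sum, and the average over $q$ can be performed by the Kuznetsov formula.

For $k=3$ the third power is removed by applying the functional equation to one of the six $L$-functions. This introduces a dual variable $m$, which becomes the level. The cusp forms contribute a relative error of about $m/Q$, and the range $m>Q^{1-\delta}$ is shown by H\"older's inequality to contribute $O(\delta^{3/2})$. The Eisenstein series produce the determinant (\ref{Phi}). For $k\ge4$ the dual variable would reach $Q^{k-2}$, and the argument fails.

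Exchanging a family of degree one $L$-functions for a degree two family goes back to Motohashi \cite{Mo}. Sums of Kloosterman sums have been applied to the present family in \cite{DPR,CLMR1}. Lowering the conductor by the Kuznetsov formula and then invoking GRH on the spectral side is the method of Baluyot, Chandee and Li \cite{BCL} for low lying zeros; see also \cite{CLM}.

\section{Transforming the characteristic function}
\subsection{The logarithmic derivative}
From now on GRH is assumed, $k\in\{2,3\}$, $Q$ is large, $\LL=\log Q$ and $s=\sigma+it$. Fix a parity $\kappa\in\{0,1\}$ and a smooth $\Psi\ge0$ supported in $[\frac12,3]$. Put $\tilde\Psi(u)=\int_0^\infty\Psi(x)x^{u-1}dx$ and
\[
\Av[f]=\frac1{Q^2}\sum_q\Psi\Big(\frac qQ\Big)\frac q{\varphi(q)}\sums_{\substack{\chi\bmod q\\ \chi(-1)=(-1)^\kappa}}f(\chi).
\]
The letter $B$ denotes a sufficiently large constant and $\varepsilon$ an arbitrarily small one. With $\mathfrak g(\chi)$ the Gauss sum and $\epsilon_\chi=\mathfrak g(\chi)/(i^\kappa\sqrt q)$, the functional equation reads
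\[
L(s,\chi)=\epsilon_\chi q^{1/2-s}\Theta(s)L(1-s,\bar\chi),\qquad
\Theta(s)=\pi^{s-1/2}\frac{\Gamma((1-s+\kappa)/2)}{\Gamma((s+\kappa)/2)} .
\]
For $0<\sigma<1$ define
\begin{gather*}
\ZZ(s)=\big(\bar\epsilon_\chi q^{s-1/2}\Theta(s)^{-1}\big)^{1/2}L(s,\chi),\qquad Y(s)=\frac2\LL\frac{L'}L(s,\chi),\\
W(s)=\frac2\LL\frac{\ZZ'}\ZZ(s)=Y(s)+\frac1\LL\Big(\log q-\frac{\Theta'}\Theta(s)\Big).
\end{gather*}
Then $\ZZ(\frac12+it)=Z_\chi(t)$ and $W(\frac12+it)=-iX_\chi(t)$.

\begin{proposition}\label{Ppos}
For $\frac12<\sigma\le\frac34$,
\begin{equation}\label{pos}
\re W(s)\ge\frac1\LL\sum_\gamma\frac{\sigma-1/2}{(\sigma-1/2)^2+(t-\gamma)^2}>0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\Lambda(s,\chi)$ be the completed $L$-function. By the Hadamard product, the sum in (\ref{pos}) equals $\re(\Lambda'/\Lambda)(s,\chi)$. Comparing termwise with the point $\frac32+it$ shows that it is at least $(\sigma-\frac12)(\frac12\log q-O(1))$. Now
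\[
\LL W(s)=2\frac{\Lambda'}\Lambda(s,\chi)+\frac12\frac{\Gamma'}\Gamma\Big(\frac{1-s+\kappa}2\Big)-\frac12\frac{\Gamma'}\Gamma\Big(\frac{s+\kappa}2\Big).
\]
The last two terms together have real part $O(\sigma-\frac12)$, uniformly in $t$. For large $Q$ this is absorbed by one of the two copies of $\re\Lambda'/\Lambda$.
\end{proof}

\subsection{Upper bounds}
The first bound is a variant of Huxley's application of the large sieve \cite{Hux}.

\begin{proposition}\label{Pls}
For $\sigma=\frac12+\eta$ with $0\le\eta\le\frac1{10}$,
\begin{equation}\label{ls1}
\Av\big[|L(s,\chi)|^{2k}\big]\ll(1+|t|)^B\min(\LL,1/\eta)^{k^2}.
\end{equation}
If $P=\sum_{n\le y}b_n\Lambda(n)\chi(n)n^{-1/2}$, with $|b_n|\le1$ and $2\le y\le Q^{1/4}$, then
\begin{equation}\label{ls2}
\Av\big[|L(s,\chi)|^{2k}|P|^2\big]\ll(1+|t|)^B\LL^{k^2}(\log y)^2 .
\end{equation}
\end{proposition}

\begin{proof}
For $|t|>Q^{1/100}$ the convexity bound suffices. Otherwise put $N=Q^{8/5}$. The approximate functional equation \cite[Th.~5.3, Prop.~5.4]{IK} gives
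\[
|L(s,\chi)|^k\ll\bigg|\sum_{n\le N}\frac{d_k(n)\chi(n)}{n^s}U_1\Big(\frac n{q^{k/2}}\Big)\bigg|+Q^{-k\eta}\bigg|\sum_{n\le N}\frac{d_k(n)\chi(n)}{n^{1-\bar s}}U_2\Big(\frac n{q^{k/2}}\Big)\bigg|+\frac1Q .
\]
Here $U_j$ depends only on $k$, $s$ and $\kappa$, and $U_j(x)$, $xU_j'(x)$ are bounded. We replace $q$ inside $U_j$ by a continuous variable $x\in[Q/2,3Q]$, using $\sup|F|^2\ll\int(|F|^2+|xF'|^2)\,dx/x$. We then apply the large sieve \cite[Th.~7.13]{IK}, in the form $\Av[|\sum_{n\le Q^2}c_n\chi(n)|^2]\ll\sum|c_n|^2$. The first sum contributes $O(\sum_{n\le N}d_k(n)^2n^{-1-2\eta})$ and the second $O(Q^{-4\eta/5}\LL^{k^2})$. This gives (\ref{ls1}).

After multiplication by $P$, both polynomials have length below $Q^2$ and coefficients $O(n^{-1/2}d_k(n)\sum_{l\mid n,\,l\le y}\Lambda(l))$. As $d_k$ is submultiplicative, the sum of their squares is
\[
\ll\LL^{k^2}\sum_{l_1,l_2\le y}\Lambda(l_1)\Lambda(l_2)\frac{d_k([l_1,l_2])^2}{[l_1,l_2]}\ll\LL^{k^2}(\log y)^2 .\qedhere
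\]
\end{proof}

Next we control the logarithmic derivative slightly to the right of the critical line. Fix $H\ge1$ and put $\sigma_0=\frac12+H/\LL$. For $\sigma=\sigma_0$, let $\MM(s)$ be the maximum of $|L(z,\chi)|$ on the disc $|z-s|\le H/(2\LL)$.

\begin{proposition}\label{Pbc}
Let $\sigma=\sigma_0$, let $\tau\in\mathbb C$ with $|\tau|\le H/8$, and fix $j\ge0$. Then
\begin{gather}
|L(s,\chi)e^{-\tau Y(s)}|\le\MM(s),\qquad\Av\big[\MM(s)^{2k}\big]\ll(1+|t|)^B\LL^{k^2},\label{bc1}\\
\Av\Big[|\ZZ(s)|^{2k}\big(|e^{-\tau W(s)}|+|W(s)|^j\big)\Big]\ll(1+|t|)^B\LL^{k^2}.\label{bc2}
\end{gather}
\end{proposition}

\begin{proof}
The disc contains no zeros, so the Borel--Carath\'eodory inequality for $\log L$ gives
\[
|Y(s)|\le\frac8H\log\frac{\MM(s)}{|L(s,\chi)|}.
\]
This implies the first claim, and also $|L|^{2k}|Y|^j\ll\MM^{2k}$. By subharmonicity, $\MM(s)^{2k}$ is bounded by a constant times the mean of $|L|^{2k}$ over the disc $|z-s|\le H/\LL$. So the second claim follows from (\ref{ls1}). Finally, Stirling's formula gives $|\ZZ|\ll(1+|t|)|L|$ and
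\begin{equation}\label{WY}
W(s)=1+Y(s)+O\big(\LL^{-1}\log(2+|t|)\big),
\end{equation}
and (\ref{bc2}) follows.
\end{proof}

\subsection{Reduction to two powers of the root number}
All of our theorems will be deduced from the following formula.

\begin{proposition}\label{Pkey}
Let $w$ be measurable, with $\int(1+|t|)^B|w(t)|\,dt<\infty$ for every $B$. Put $C_k=\frac12R_k\tilde\Psi(2)$. With $s=\sigma_0+it$, and uniformly for complex $|\tau|\le H/8$,
\begin{equation}\label{key}
\Av\Big[\int_{\mathbb R}w(t)\ZZ(s)^{2k}e^{-\tau W(s)}dt\Big]=\LL^{k^2}\Big(C_k\,e^{-\tau}\Phi_k(\tau)\int_{\mathbb R}w(t)\,dt+o(1)\Big).
\end{equation}
\end{proposition}

The proof occupies the rest of this section and the next. By (\ref{bc2}) it is enough to treat a set of $w$ which is dense in $L^1((1+|t|)^Bdt)$. Since $|\Theta(\frac12+it)|=1$, we may take
\begin{equation}\label{w}
w(t)=\tilde V(\tfrac12+it)\Theta(\tfrac12+it)^2,\qquad\tilde V(s)=\int_0^\infty V(x)x^{s-1/2}\frac{dx}x,\qquad V\in C_c^\infty(0,\infty).
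\end{equation}

Define a multiplicative function $a(n)$, depending on $k$ and $\tau/\LL$, by
\[
A(s)=\sum_{n\ge1}\frac{a(n)}{n^s}=\zeta(s)^{k+2}\exp\Big(-\frac{2\tau}\LL\frac{\zeta'}\zeta(s)\Big)=\prod_pA_p(p^{-s}),
\]
where
\[
A_p(x)=(1-x)^{-k-2}\exp\Big(\frac{2\tau\log p}\LL\,\frac x{1-x}\Big).
\]
For $|x|\le p^{-\varepsilon}$ we have $A_p(x)^{\pm1}\ll_\varepsilon1$, uniformly in $p$ and $Q$. Hence the $\nu$th Taylor coefficients of $A_p^{\pm1}$ are $O(p^{\varepsilon\nu})$, and $a(n)\ll n^\varepsilon$.

We also need a cutoff. Fix a smooth $g$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and put $\hat g(z)=-z^{-1}\int g'(x)e^{zx}dx$. This has residue $1$ at its only pole $z=0$, and decays rapidly on vertical lines. For fixed $0<\delta<\frac14$ put $M=Q^{1-2\delta}$, $\Delta=\delta\LL$ and
\begin{equation}\label{g3}
g_3(m)=g\Big(\frac{\log(m/M)}\Delta\Big)=\frac1{2\pi i}\int_{\re z=c}\Delta\hat g(\Delta z)\Big(\frac Mm\Big)^zdz\qquad(c>0).
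\end{equation}
Let $g_2(m)$ be the indicator of $m=1$. In both cases $g_k(m)=0$ for $m>Q^{1-\delta}$. Define
\begin{equation}\label{Sk}
S_k=\Av\bigg[\bar\epsilon_\chi^{\,2}\sum_{m,n\ge1}\frac{g_k(m)a(n)\bar\chi(m)\chi(n)}{\sqrt{mn}}V\Big(\frac n{q^2m}\Big)\bigg].
\end{equation}

\begin{proposition}\label{Pred}
For $w$ as in (\ref{w}) and $Q$ large in terms of $\delta$, the left side of (\ref{key}) equals $2\pi e^{-\tau}S_k+O(\delta^{3/2}\LL^{k^2})$. The implied constant is independent of $\delta$.
\end{proposition}

\begin{proof}
By Proposition \ref{Pbc} and (\ref{WY}), replacing $w(t)$ by $\tilde V(s)\Theta(s)^2$ and $e^{-\tau W}$ by $e^{-\tau}e^{-\tau Y}$ costs $O(\LL^{k^2-1})$. Apart from the factor $e^{-\tau}$, the integrand becomes
\begin{equation}\label{intg}
\tilde V(s)\Theta(s)^{2-k}\bar\epsilon_\chi^{\,k}q^{k(s-1/2)}L(s,\chi)^{2k}e^{-\tau Y(s)} .
\end{equation}
For $k=2$ we move to $\sigma=2$, which is permitted since $Y(s)=o(\log|t|)$ for fixed $\chi$ and $\sigma\ge\sigma_0$. Expanding the Dirichlet series and inverting the Mellin transform gives $2\pi S_2$.

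For $k=3$ we split one factor as $L=L^\sharp+L^\flat$, where
\[
L^\sharp=\epsilon_\chi q^{1/2-s}\Theta(s)\sum_mg_3(m)\bar\chi(m)m^{s-1}.
\]
The factors $\epsilon_\chi$ and $\Theta(s)$ here each cancel one power in (\ref{intg}), so the same shift shows that $L^\sharp$ contributes $2\pi S_3$.

To estimate $L^\flat$, insert (\ref{g3}) in $L^\sharp$ and move the contour to the left of $z=0$. The residue is $L(s,\chi)$. Applying the functional equation in the remaining integral gives
\[
L^\flat=-\frac1{2\pi i}\int_{\re z=1}\hat g(-z)\Big(\frac qM\Big)^{z/\Delta}\frac{\Theta(s)}{\Theta(s+z/\Delta)}L\Big(s+\frac z\Delta,\chi\Big)dz .
\]
Here $(q/M)^{1/\Delta}\ll1$, and the ratio of gamma factors is $O(1+|t|+|z|)$. Minkowski's inequality and (\ref{ls1}), with $\eta\ge1/\Delta$, give $\Av[|L^\flat|^6]\ll(1+|t|)^B(\delta\LL)^9$. By (\ref{bc1}) and H\"older's inequality,
\[
\Av\big[|L^\flat L^5e^{-\tau Y}|\big]\le\Av\big[|L^\flat|\MM^5\big]\ll(1+|t|)^B\delta^{3/2}\LL^9 .
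\]
The other factors in (\ref{intg}) are bounded and decay rapidly in $t$.
\end{proof}

\subsection{Reduction to Kloosterman sums}
Let $S(m,n;d)$ be the Kloosterman sum and $c_r(n)$ the Ramanujan sum. A bar over an integer denotes its inverse to the relevant modulus.

\begin{proposition}\label{Pkl}
For all integers $q\ge1$ and $n$,
\begin{equation}\label{kl}
\frac1{\varphi(q)}\sums_{\chi\bmod q}\mathfrak g(\chi)^2\bar\chi(n)=\sum_{\substack{dr=q\\(d,r)=1}}\frac{\mu(r)^2c_r(n)}{\varphi(r)}S(1,n\bar r^2;d).
\end{equation}
\end{proposition}

\begin{proof}
By the Chinese remainder theorem, both sides satisfy $T_{q_1q_2}(n)=T_{q_1}(n\bar q_2^{\,2})T_{q_2}(n\bar q_1^{\,2})$ for $(q_1,q_2)=1$. So we may take $q=p^\nu$.

If $p\nmid n$, the sum over all characters modulo $q$ is $\varphi(q)S(1,n;q)$. The imprimitive characters have $\mathfrak g(\chi)=0$ when $\nu\ge2$. When $\nu=1$ the principal character has $\mathfrak g(\chi)=-1$, and removing it gives the term $r=p$.

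If $p\mid n$, the left side is zero. So is the right side, since $S(1,n;p)=-1$ and $S(1,n;p^\nu)=0$ for $\nu\ge2$.
\end{proof}

We have $\bar\epsilon_\chi^{\,2}=(-1)^\kappa\mathfrak g(\bar\chi)^2/q$. Detect the parity in (\ref{Sk}) by $\frac12(1+(-1)^\kappa\chi(-1))$, and apply (\ref{kl}) with $n$ replaced by $\pm n\bar m$. With $\eta_+=(-1)^\kappa$ and $\eta_-=1$, this gives
\[
S_k=\frac1{2Q^2}\sum_\pm\eta_\pm\sum_{\substack{m,n,r\\(m,r)=1}}\frac{g_k(m)a(n)\mu(r)^2c_r(n)}{\sqrt{mn}\,\varphi(r)}\sum_{(d,mr)=1}S(1,\pm n\overline{mr^2};d)\Psi\Big(\frac{dr}Q\Big)V\Big(\frac n{d^2r^2m}\Big).
\]
Now substitute $c_r(n)=\sum r_1\mu(r_2)$, summed over $r_1r_2=r$ with $r_1\mid n$. Replace $n$ by $r_1n$ and put
\[
\ell=mr_1r_2^2,\qquad x=\frac{\sqrt n}{d\sqrt\ell}.
\]
The Kloosterman sum becomes $S(\bar\ell,\pm n;d)$, the argument of $V$ becomes $x^2$, and $dr=\sqrt{r_1n/m}\,/x$. Define $\phi_u(4\pi x)=x^{u-1}V(x^2)$ and
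\[
K^\pm(\ell,n;\phi)=\sum_{(d,\ell)=1}\frac{S(\bar\ell,\pm n;d)}{d\sqrt\ell}\,\phi\Big(\frac{4\pi\sqrt n}{d\sqrt\ell}\Big).
\]
Mellin inversion of $\Psi$, on a line with $\re u$ large, now yields
\begin{multline}\label{SK}
S_k=\frac12\sum_\pm\frac{\eta_\pm}{2\pi i}\int\tilde\Psi(u)Q^{u-2}\sum_{\substack{(m,r_1r_2)=1\\ r_1r_2\le3Q}}g_k(m)\frac{\mu(r_1r_2)^2\mu(r_2)}{\varphi(r_1r_2)}\Big(\frac m{r_1}\Big)^{(u-1)/2}\\
\times\sum_{n\ge1}\frac{a(r_1n)}{n^{u/2}}K^\pm(\ell,n;\phi_u)\,du .
\end{multline}
The support of $\phi_u$ is a fixed compact subset of $(0,\infty)$. This will keep the spectral parameters essentially bounded.

\section{Spectral evaluation of $S_k$}
\subsection{The Kuznetsov formula}\label{S31}
We use the group $\Gamma_0(\ell)$ and the pair of cusps $\infty$ and $0$. The scaling matrix $\sigma_\infty$ is the identity, and that of the cusp $0$ is the Fricke involution $z\mapsto-1/(\ell z)$. For a cusp $\mathfrak c$, write the $n$th Fourier coefficient at $\mathfrak b\in\{\infty,0\}$ of the Eisenstein series $E_{\mathfrak c}(z,\omega)$ as
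\[
\frac{2\pi^\omega}{\Gamma(\omega)}|n|^{\omega-1/2}\rho_{\mathfrak c,\mathfrak b}(n,\omega)\sqrt y\,K_{\omega-1/2}(2\pi|n|y).
\]
From now on $\omega=\frac12+i\xi$ with $\xi$ real.

The Kuznetsov formula \cite[Th.~1]{DI} (see also \cite[\S4.1]{Dr}) states that for $\phi\in C_c^\infty(0,\infty)$,
\begin{equation}\label{kuz}
K^\pm(\ell,n;\phi)=\sum_j\phi^\pm(t_j)\rho_{j,\infty}(\pm n)\overline{\rho_{j,0}(1)}+\frac1\pi\sum_{\mathfrak c}\int_{\mathbb R}\phi^\pm(\xi)\,n^{i\xi}\rho_{\mathfrak c,\infty}(\pm n,\omega)\overline{\rho_{\mathfrak c,0}(1,\omega)}\,d\xi .
\end{equation}
The index $j$ runs over orthonormal bases of the Maass cusp forms and, for the plus sign, of the holomorphic cusp forms. The parameter $t_j$ is the spectral parameter or the weight. The Fourier coefficients $\rho_{j,\mathfrak b}(n)$ are normalised so that for a newform they are proportional to the Hecke eigenvalues $\lambda(n)$. The transforms are
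\[
\phi^+(\xi)=\frac{\pi i}{2\sinh\pi\xi}\int_0^\infty\big(J_{2i\xi}(x)-J_{-2i\xi}(x)\big)\phi(x)\frac{dx}x,\qquad
\phi^-(\xi)=2\cosh\pi\xi\int_0^\infty K_{2i\xi}(x)\phi(x)\frac{dx}x ,
\]
with the corresponding $J$-Bessel transform for holomorphic forms.

We need three further known facts.

\begin{enumerate}
\item[(i)] For $u$ in a fixed vertical strip and every $B$, there is a $B'$ such that $\phi_u^\pm(t_0)\ll(1+|u|)^{B'}(1+|t_0|)^{-B}$. This holds throughout the spectrum, exceptional eigenvalues included. It follows on integrating by parts with the Bessel equation; compare \cite[Lemma 7.1]{DI}.
\item[(ii)] Uniformly in $\ell$, for $T\ge1$ and $\mathfrak b\in\{\infty,0\}$, we have \cite[Th.~2]{DI}
\[
\sum_{|t_j|\le T}|\rho_{j,\mathfrak b}(1)|^2+\sum_{\mathfrak c}\int_{-T}^T|\rho_{\mathfrak c,\mathfrak b}(1,\omega)|^2d\xi\ll T^2 .
\]
\item[(iii)] The bases can be chosen as follows (\cite[\S5]{BM}, \cite{SPY}). Each newform $\mathfrak f$ of level dividing $\ell$, normalised on $\Gamma_0(\ell)$, is a basis element. Its class of oldforms has at most $d_2(\ell)$ basis elements, and each of these satisfies
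\[
\rho_{j,\infty}(\pm n)=\rho_{\mathfrak f,\infty}(\pm1)\sum_{l\mid(n,\ell)}x_j(l)\sqrt l\,\lambda_{\mathfrak f}(n/l),\qquad x_j(l)\ll\ell^\varepsilon .
\]
Also $|\rho_{\mathfrak f,\infty}(-1)|=|\rho_{\mathfrak f,\infty}(1)|$ for Maass forms.
\end{enumerate}

The cusps are indexed by $f\mid\ell$ and a reduced residue $v$ modulo $f^*=(f,\ell/f)$. The cusp $(f,v)$ has width $\ell/(ff^*)$. Unfolding the Eisenstein series gives (see \cite[\S3]{DI}, \cite{KY})
\begin{equation}\label{eis}
\rho_{(f,v),\infty}(n,\omega)=\Big(\frac{ff^*}\ell\Big)^\omega\sum_{\substack{c\ge1\\(c,\ell)=f}}\frac1{c^{2\omega}}\sum_{\substack{d\bmod c,\ (d,c)=1\\-dc/f\equiv v\bmod f^*}}e^{2\pi ind/c},
\end{equation}
understood by analytic continuation. For a character $\psi$ modulo $f^*$ put $\rho_{f,\psi,\mathfrak b}=\sum_v\psi(v)\rho_{(f,v),\mathfrak b}$. By orthogonality, the sum over $\mathfrak c$ in (\ref{kuz}) may be replaced by a sum over pairs $(f,\psi)$ with weight $1/\varphi(f^*)$. We call the terms with $\psi$ principal the \emph{principal part}.

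\subsection{Bounding the terms outside the principal part}
This is where GRH in degree two is used.

\begin{proposition}\label{Ptw}
Let $\lambda(n)$ be either the Hecke eigenvalues of a newform of level dividing $\ell$ and parameter $t_0$, or the coefficients of $L(s+it_0,\psi)L(s-it_0,\bar\psi)$, where $\psi$ is primitive with conductor greater than $1$ and dividing $\ell$. Then $\sum_{(n,\ell)=1}a(n)\lambda(n)n^{-s}$ continues holomorphically to $\sigma\ge\frac12+2\varepsilon$. There it is $O(\mathcal C^\varepsilon)$, where $\mathcal C=\ell(2+|s|)(2+|t_0|)$.
\end{proposition}

\begin{proof}
For $p\nmid\ell$ let $\alpha,\alpha^{-1}$ be the local parameters, so that $|\alpha|^{\pm1}\le p^{7/64}$ \cite{Ki}. Write $1/A_p(x)=\sum_\nu b_\nu x^\nu$. Since $\lambda(p^\nu)=(\alpha^{\nu+1}-\alpha^{-\nu-1})/(\alpha-\alpha^{-1})$, we have
\begin{align*}
\sum_{\nu\ge0}a(p^\nu)\lambda(p^\nu)x^\nu&=\frac{\alpha A_p(\alpha x)-\alpha^{-1}A_p(x/\alpha)}{\alpha-\alpha^{-1}}\\
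&=A_p(\alpha x)A_p(x/\alpha)\Big(1-\sum_{\nu\ge2}b_\nu\lambda(p^{\nu-2})x^\nu\Big).
\end{align*}
At $x=p^{-s}$ the last factor is $1+O(p^{-1-2\varepsilon})$. Put $F(s)=\sum\lambda(n)n^{-s}$. Our series therefore equals
\[
F(s)^{k+2}\exp\Big(-\frac{2\tau}\LL\frac{F'}F(s)\Big)
\]
times a bounded holomorphic Euler product, and times a bounded factor for each $p\mid\ell$.

The function $F$ is entire and has no zeros in $\sigma>\frac12$. The Borel--Carath\'eodory inequality gives $\log F\ll\log\mathcal C$ for $\sigma\ge\frac12+\varepsilon/2$, while $\log F\ll1$ for $\sigma\ge2$. By the three circles theorem and Cauchy's formula, both $\log F$ and $F'/F$ are $O((\log\mathcal C)^{1-\eta})$ for $\sigma\ge\frac12+2\varepsilon$, with some $\eta=\eta(\varepsilon)>0$. This gives the bound.
\end{proof}

\begin{proposition}\label{Perr}
When (\ref{kuz}) is substituted in (\ref{SK}), the terms outside the principal part contribute $O(Q^{-\delta/2})$.
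\end{proposition}

\begin{proof}
For $\re u$ large, all sums converge absolutely by (i)--(iii) and (\ref{eis}). So the sum over $n$ can be taken inside the spectral sum. We then move to $\re u=1+4\varepsilon$, and write $s=u/2$. Note that $r_1\mid\ell$.

For a cusp form, (iii) reduces the sum over $n$ to the series $l^{1/2-s}\sum_na(r_1ln)\lambda_{\mathfrak f}(n)n^{-s}$ with $l\mid\ell$. Each is the series of Proposition \ref{Ptw} times a sum over $n\mid\ell^\infty$, and the latter is $O(\ell^{O(\varepsilon)})$. Thus
\[
\sum_n\frac{a(r_1n)\rho_{j,\infty}(\pm n)}{n^s}\ll\mathcal C^{O(\varepsilon)}|\rho_{\mathfrak f,\infty}(1)| .
\]

Next take a pair $(f,\psi)$ with $\psi$ not principal. Identify $\psi$ with the primitive character, of conductor $q^*>1$, which induces it. For $q^*\mid c$ we have the classical evaluation
\[
\sum_{\substack{d\bmod c\\(d,c)=1}}\psi(d)e^{2\pi ind/c}=\mathfrak g(\psi)\sum_{l\mid(n,c/q^*)}l\,\bar\psi\Big(\frac nl\Big)(\mu\psi)\Big(\frac c{lq^*}\Big).
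\]
In (\ref{eis}) write $c=fc_1c_2$ and $n=n_1n_2$, where $c_1n_1\mid\ell^\infty$ and $(c_2n_2,\ell)=1$. Summing over $c_2$ gives
\[
n^{i\xi}\rho_{f,\psi,\infty}(\pm n,\omega)=\frac{\lambda(n_2)\varrho(n_1)}{L^{(\ell)}(2\omega,\psi^2)} .
\]
Here $\lambda$ is as in Proposition \ref{Ptw} with $t_0=\xi$, the superscript $(\ell)$ removes the Euler factors at $p\mid\ell$, and
\[
|\varrho(n_1)|\le\Big(\frac{f^*q^*}{f\ell}\Big)^{1/2}\sum_{c_1\mid\ell^\infty}\frac1{c_1}\sum_{l\mid(n_1,fc_1/q^*)}l\,\mu\Big(\frac{fc_1}{lq^*}\Big)^2 .
\]
For each $c_1$ at most $d_2(\ell)$ values of $l$ occur, all with $l\le fc_1/q^*$. The sum of $|a(r_1n_1)n_1^{-s}|$ over the multiples $n_1$ of $l$ is $O(\ell^{O(\varepsilon)}l^{-1/2})$. Hence
\[
\sum_{n_1}|a(r_1n_1)\varrho(n_1)n_1^{-s}|\ll\ell^{O(\varepsilon)}(f^*/\ell)^{1/2}\le\ell^{O(\varepsilon)} .
\]
Since also $1/L^{(\ell)}(2\omega,\psi^2)\ll\mathcal C^\varepsilon$, the whole sum over $n$ is $O(\mathcal C^{O(\varepsilon)})$. The total weight of the pairs $(f,\psi)$ is $d_2(\ell)$.

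In both cases Cauchy's inequality, with (i)--(iii), now bounds the contribution to the second line of (\ref{SK}) by $\ell^{O(\varepsilon)}(1+|u|)^{O(1)}$. As $\ell\ll Q^3$ and $\tilde\Psi$ decays rapidly, the total is
\[
\ll Q^{-1+O(\varepsilon)}\sum_{m\le Q^{1-\delta}}\ \sum_{r_1r_2\le3Q}\frac1{\varphi(r_1r_2)}\ll Q^{-\delta+O(\varepsilon)} .\qedhere
\]
\end{proof}

\subsection{The principal part as an Euler product}
For $\psi$ principal, (\ref{eis}) gives
\[
\rho_{f,\psi,\infty}(\pm n,\omega)=\rho_f(n,\omega):=\Big(\frac{ff^*}\ell\Big)^\omega\sum_{(c,\ell)=f}\frac{c_c(n)}{c^{2\omega}} .
\]
The Fricke involution interchanges the cusps indexed by $f$ with those indexed by $\ell/f$. So the principal part of (\ref{kuz}) is $\pi^{-1}\int\phi^\pm(\xi)E(\ell,n)\,d\xi$, where
\begin{equation}\label{E}
E(\ell,n)=n^{i\xi}\sum_{f\mid\ell}\frac{\rho_f(n,\omega)\rho_{\ell/f}(1,\bar\omega)}{\varphi(f^*)}=\frac1{|\zeta(2\omega)|^2}\prod_pe_p\big(v_p(\ell),v_p(n)\big),
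\end{equation}
and $v_p$ is the $p$-adic valuation.

For $p\nmid\ell$ the local factor is $e_p(0,\nu)=\sum_{j=0}^\nu p^{(\nu-2j)i\xi}$. Suppose $p^\alpha\|\ell$ with $\alpha\ge1$. Since $c_c(1)=\mu(c)$, only $v_p(f)=\alpha$ and $v_p(f)=\alpha-1$ contribute. They give, in this order, the two terms of
\begin{equation}\label{ep}
\frac{|1-p^{-2\omega}|^2}{p^{i\nu\xi}}e_p(\alpha,\nu)=p^{-\alpha\bar\omega}\sum_{j\ge\alpha}\frac{c_{p^j}(p^\nu)}{p^{2j\omega}}-
\begin{cases}p^{-\omega-2\bar\omega},&\alpha=1,\\[1mm]
\dfrac{p^{-\alpha\bar\omega}}{p-1}\,\dfrac{c_{p^{\alpha-1}}(p^\nu)}{p^{2(\alpha-1)\omega}},&\alpha\ge2.\end{cases}
\end{equation}
Recall that $c_{p^j}(p^\nu)$ equals $\varphi(p^j)$ for $j\le\nu$, equals $-p^\nu$ for $j=\nu+1$, and vanishes for larger $j$. It follows that $e_p(\alpha,\nu)=0$ for $\alpha>\nu+2$, and that
\begin{equation}\label{epb}
\begin{gathered}
e_p(\alpha,\nu)\ll(\nu+1)p^{-\alpha/2-\max(0,\alpha-\nu)},\\
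e_p(1,0)=-p^{-3/2}(p^{i\xi}+p^{-i\xi})+O(p^{-5/2}),\qquad e_p(1,1)=p^{-1/2}+O(p^{-3/2}).
\end{gathered}
\end{equation}

Substitute the principal part in (\ref{SK}), and for $k=3$ insert (\ref{g3}) with variable $z_3$. Make the change of variables
\[
u=2+z_1+z_2,\qquad i\xi=\tfrac12(z_1-z_2),\qquad\frac{du}{2\pi i}\,\frac{d\xi}\pi=2\,\frac{dz_1}{2\pi i}\,\frac{dz_2}{2\pi i}.
\]
We take $\re z_1=\re z_2=1/\LL$ and $\re z_3=2/\LL$. No poles are crossed, since everything converges absolutely on these lines.

Without the condition $r_1r_2\le3Q$, the sum over $m,r_1,r_2,n$ would be $D=|\zeta(2\omega)|^{-2}\prod_pD_p$, where
\begin{multline}\label{Dp}
D_p=\sum_{\nu\ge0}\frac{a(p^\nu)}{p^{\nu u/2}}\sum_{\alpha\ge0}p^{\alpha((u-1)/2-z_3)}e_p(\alpha,\nu)\\
+\frac1{p-1}\sum_{\nu\ge0}\frac{p^{(1-u)/2}a(p^{\nu+1})e_p(1,\nu)-a(p^\nu)e_p(2,\nu)}{p^{\nu u/2}} .
\end{multline}
For $k=2$ only $\alpha=0$ is kept in the first line.

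The second line of (\ref{Dp}) comes from $p\mid r_1r_2$, and by (\ref{epb}) it is $O(p^{-3+\varepsilon})$. Thus even with an extra factor $r_1r_2$, the sum of absolute values is $O(|\zeta(2\omega)|^{-2}\LL^{O(1)})$. Dropping the condition $r_1r_2\le3Q$ therefore costs $O(Q^{-1}\LL^{O(1)})$.

Again by (\ref{epb}),
\[
D_p=1+a(p)\sum_{j=1}^kp^{-1-z_j}-\mathbf 1_{k=3}\sum_{j=1}^2p^{-1-z_3+z_j}+O(p^{-3/2}).
\]
Consequently
\begin{equation}\label{D}
D=\frac{R(z)\prod_{j=1}^kA(1+z_j)}{\zeta(1+z_1-z_2)\prod_{1\le i<j\le k}\zeta(1+z_j-z_i)},
\end{equation}
where $R(z)$ is an Euler product whose factors are uniformly $1+O(p^{-3/2})$. In particular $R(z)$ is bounded, and it tends to a limit as $z\to0$ and $\tau/\LL\to0$. The calculation in the Appendix shows that this limit is the constant $R_k$ of (\ref{Rk}).

Together with Proposition \ref{Perr}, this gives
\begin{equation}\label{S2}
S_2=\frac1{(2\pi i)^2}\iint\tilde\Psi(u)Q^{z_1+z_2}\sum_\pm\eta_\pm\phi_u^\pm(\xi)\,D\,dz_1dz_2+o(1).
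\end{equation}
For $S_3$ the same formula holds with a further integration against $\Delta\hat g(\Delta z_3)M^{z_3}dz_3/2\pi i$.

\subsection{Evaluating the integral (\ref{S2}) as a determinant}
On our contours we have
\[
\zeta(1+z_j)\ll\frac{(1+|z_j|)^2}{|z_j|},\qquad\frac{\zeta'}\zeta(1+z_j)\ll\LL ,
\]
and $1/\zeta(1+z)\ll|z|$ for $\re z\ge0$. The powers of $1+|z_j|$ are absorbed by the rapid decay of $\tilde\Psi(u)\phi_u^\pm(\xi)$ and of $\hat g$.

Replace each $z_j$ by $z_j/\LL$. After a factor $\LL^{k^2}$ has been taken out, the integrand is bounded by a constant times
\[
\frac{|z_1-z_2|^2}{|z_1z_2|^4}\quad(k=2),\qquad
\frac{|z_1-z_2|^2|z_3-z_1||z_3-z_2|}{|z_1z_2|^5|z_3|^6}\quad(k=3).
\]
Both are integrable on the lines $\re z_1=\re z_2=1$, $\re z_3=2$. Pointwise we have
\[
\LL^{-k-2}A(1+z/\LL)\to z^{-k-2}e^{2\tau/z}.
\]
By dominated convergence, uniformly in $\tau$,
\begin{equation}\label{Slim}
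\LL^{-k^2}S_k\to R_k\tilde\Psi(2)\,J_k\sum_\pm\eta_\pm\phi_2^\pm(0).
\end{equation}
Here, with $d\nu(z)=z^{-2k}e^{z+2\tau/z}dz/2\pi i$ and $\mathcal V=\prod_{1\le i<j\le k}(z_j-z_i)$,
\begin{align*}
J_2&=\iint(z_1-z_2)\,\mathcal V\,d\nu(z_1)d\nu(z_2),\\
J_3&=\iiint(z_1-z_2)z_1z_2\,\mathcal V\,\big(\delta z_3\hat g(\delta z_3)e^{-2\delta z_3}\big)\,d\nu(z_1)d\nu(z_2)d\nu(z_3).
\end{align*}

As $\delta\to0$, the bracketed factor in $J_3$ tends boundedly to $1$. Once it is removed, antisymmetry in $z_1,z_2$ shows that in both cases the integral is
\[
2\int\mathcal V\prod_{i=1}^kz_i^{k-i}d\nu(z_i)=2\det\Big[\int z^{k-i+j-1}d\nu(z)\Big]_{i,j=1}^k=2\Phi_k(\tau).
\]
The last step uses $\mathcal I_n(x)=\frac1{2\pi i}\int z^{-n-1}e^{z+x/z}dz$ for $n\ge1$.

It remains to evaluate the Bessel transforms. At $\xi=0$ the kernels of $\phi^+$ and $\phi^-$ are $-\pi Y_0$ and $2K_0$ respectively. For $\frac34<\sigma<1$ we have the Mellin transform
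\[
\int_0^\infty\big(4K_0-(-1)^\kappa2\pi Y_0\big)(4\pi\sqrt y)\,y^{-s}dy=2(2\pi)^{2s-2}\Gamma(1-s)^2\big(1-(-1)^\kappa\cos\pi s\big)=\Theta(s)^2 .
\]
Therefore, by (\ref{w}),
\begin{align*}
\sum_\pm\eta_\pm\phi_2^\pm(0)&=\frac14\int_0^\infty\big(4K_0-(-1)^\kappa2\pi Y_0\big)(4\pi\sqrt y)\frac{V(y)}{\sqrt y}\,dy\\
&=\frac1{8\pi i}\int_{\sigma=1/2}\tilde V(s)\Theta(s)^2ds=\frac1{8\pi}\int_{\mathbb R}w(t)\,dt .
\end{align*}
Substitute this in (\ref{Slim}) and use Proposition \ref{Pred}. Letting first $Q\to\infty$ and then $\delta\to0$ gives (\ref{key}). This completes the proof of Proposition \ref{Pkey}.

\section{Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}}
\subsection{Convergence in law}\label{S41}
Define a positive measure $\mathfrak m_Q$ on $\mathbb R^2$ by
\[
\int F\,d\mathfrak m_Q=\LL^{-k^2}\Av\Big[\int_{\mathbb R}e^{-t^2}Z_\chi(t)^{2k}F\big(t,X_\chi(t)\big)\,dt\Big].
\]
Take $F(t,x)=e^{i\lambda t+i\tau x}$, with $\lambda$ real and $\tau\ge0$. The integrand is then the boundary value of
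\[
e^{(s-1/2)^2+\lambda(s-1/2)}\ZZ(s)^{2k}e^{-\tau W(s)} .
\]
By Proposition \ref{Ppos} we have $|e^{-\tau W}|\le1$ for $\frac12<\sigma\le\frac34$. So the line of integration may be moved to $\sigma_0$, where we choose $H=\max(1,8\tau)$. By (\ref{bc2}) the first factor can there be replaced by $e^{-t^2+i\lambda t}$. Proposition \ref{Pkey} gives
\[
\int e^{i\lambda t+i\tau x}d\mathfrak m_Q\to C_ke^{-\tau}\Phi_k(\tau)\int_{\mathbb R}e^{-t^2+i\lambda t}dt .
\]
Negative $\tau$ follows by complex conjugation. By (\ref{cf}) and L\'evy's continuity theorem, $\mathfrak m_Q$ converges weakly to $C_k\Phi_k(0)$ times the product of $e^{-t^2}dt$ and the law of $\mathbf X(k)$.

\subsection{Uniform integrability}
\begin{proposition}\label{Pui}
For each $0<\nu<1$, the integral $\int(|x|^{2k+\nu}+|x|^{-\nu})\,d\mathfrak m_Q$ is bounded as $Q\to\infty$.
\end{proposition}

\begin{proof}
Take $H=1$. For $0<\theta<1$, the function $W_\theta=(W+\theta)/(1+\theta W)$ is holomorphic on $\frac12\le\sigma\le\sigma_0$, and takes its values in a compact subset of the right half plane. Moreover
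\[
\re W_\theta^{\pm\nu}\ge\cos(\pi\nu/2)|W_\theta|^{\pm\nu},\qquad|W_\theta|^{\pm1}\le|W|^{\pm1}+1 .
\]
Integrate $e^{(s-1/2)^2}(\ZZ W)^{2k}W_\theta^\nu$ and $e^{(s-1/2)^2}\ZZ^{2k}W_\theta^{-\nu}$ along the critical line. On that line the factors multiplying $W_\theta^{\pm\nu}$ are real and of constant sign. Move the contours to $\sigma_0$, take real parts, and let $\theta\to0$ using Fatou's lemma. This gives
\[
\int\big(|x|^{2k+\nu}+|x|^{-\nu}\big)d\mathfrak m_Q\ll\LL^{-k^2}\int_{\mathbb R}e^{-t^2}\Av\Big[|\ZZ(s)|^{2k}\Big(1+|W(s)|^{2k+1}+\frac1{\re W(s)}\Big)\Big]dt,
\]
with $s=\sigma_0+it$. The first two terms are bounded by (\ref{bc2}).

For the third, let $\lambda_j=2^{-j}\LL$ for $j\ge2$, and put
\[
P_j=\sum_{n\le e^{\lambda_j}}\frac{\Lambda(n)\chi(n)}{n^{1/2+it}}\Big(1-\frac{\log n}{\lambda_j}\Big).
\]
Apply the explicit formula \cite[Th.~5.12]{IK} to the Fej\'er kernel $F(x)=(2\sin(x/2)/x)^2$. The archimedean density $\re\frac{\Gamma'}\Gamma$ is bounded below, so
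\[
\sum_\gamma F\big(\lambda_j(\gamma-t)\big)\ge\lambda_j^{-1}\big(\log q-O(1)-2|P_j|\big).
\]
We also have $F(\lambda_jx)\le5\cdot4^j/(1+\LL^2x^2)$. By (\ref{pos}), the inequality $|P_j|\le\LL/4$ therefore implies $\re W(s)\ge2^{-j}/20$. There is a least such $j$, because $P_j=0$ for large $j$. Hence
\[
\frac1{\re W(s)}\ll1+\sum_{j\ge2}2^j\frac{|P_j|^2}{\LL^2}.
\]
By (\ref{ls2}), the $j$th term contributes $O(2^{-j})$.
\end{proof}

\subsection{Proof of Theorems \ref{T2} and \ref{T1}}\label{S43}
It is enough to treat $f\ge0$. By \S\ref{S41}, and by Proposition \ref{Pui} with a larger value of $\nu$, we may test $\mathfrak m_Q$ against $e^{t^2}\mathbf 1_I(t)f(x)$. This gives
\[
\LL^{-k^2}\Av\Big[\int_IZ_\chi(t)^{2k}f(X_\chi(t))\,dt\Big]\to\tfrac12R_k\tilde\Psi(2)\,|I|\,\Phi_k(0)\,\mathbb Ef(\mathbf X(k)).
\]
Add the two parities. Then approximate the indicator of $(1,2]$ by $\Psi$ from above and from below, so that $\tilde\Psi(2)\to\frac32$.

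The number of primitive characters modulo $q$, divided by $\varphi(q)$, is a multiplicative function with mean value $\prod_p(1-p^{-2}-p^{-3})=R_0$. So the denominator of $\langle\cdot\rangle_Q$ is asymptotic to $\frac32R_0Q^2$, and Theorem \ref{T2} follows.

Finally,
\[
|Z_\chi|^{2k-2h}|Z_\chi'|^{2h}=(\LL/2)^{2h}Z_\chi^{2k}|X_\chi|^{2h}.
\]
Taking $f(x)=|x|^{2h}$ and using (\ref{cf}) gives Theorem \ref{T1}.

\subsection{Proof of Theorem \ref{T3}}
Let $w(t)$ be $e^{-t^2}\cos\lambda t$ or $e^{-t^2}\sin\lambda t$, and consider
\[
w\big(-i(s-\tfrac12)\big)\ZZ(s)^{2k}W(s)^{2k+1}.
\]
This function is regular at a multiple zero of $L(s,\chi)$. At a simple zero it has a simple pole with residue
\[
(-1)^k(2/\LL)^{2k+1}w(\gamma)|L'(\tfrac12+i\gamma,\chi)|^{2k}.
\]
Under $s\mapsto1-\bar s$ the function changes to minus its complex conjugate. The residue theorem on the strip $1-\sigma_0\le\sigma\le\sigma_0$, with $H=1$, therefore gives
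\[
\sum_\gamma w(\gamma)|L'(\tfrac12+i\gamma,\chi)|^{2k}=\frac{(-1)^k}\pi\Big(\frac\LL2\Big)^{2k+1}\re\int_{\mathbb R}w\big(-i(s-\tfrac12)\big)\ZZ(s)^{2k}W(s)^{2k+1}dt,
\]
with $s=\sigma_0+it$.

On averaging, (\ref{bc2}) allows the weight on the right to be replaced by $w(t)$. Since (\ref{key}) is uniform on a complex disc, it may be differentiated $2k+1$ times at $\tau=0$. We obtain
\[
\Av\Big[\sum_\gamma w(\gamma)|L'(\tfrac12+i\gamma,\chi)|^{2k}\Big]=\frac{\LL^{k(k+2)+1}}{2\pi}\Big(C_kG_k\int_{\mathbb R}w(t)\,dt+o(1)\Big),
\]
where
\[
G_k=\frac{(-1)^{k+1}}{4^k}\,\frac{d^{2k+1}}{d\tau^{2k+1}}\big(e^{-\tau}\Phi_k(\tau)\big)\Big|_{\tau=0}.
\]
Expanding (\ref{Phi}), the ratios $\Phi_k^{(n)}(0)/\Phi_k(0)$ for $n=0,\dots,2k+1$ are
\[
1,\ 1,\ \tfrac{14}{15},\ \tfrac45,\ \tfrac{22}{35},\ \tfrac{143}{315}\quad(k=2),\qquad
1,\ 1,\ \tfrac{34}{35},\ \tfrac{32}{35},\ \tfrac{262}{315},\ \tfrac{46}{63},\ \tfrac{4996}{8085},\ \tfrac{8731}{17325}\quad(k=3).
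\]
Hence
\[
G_2=\frac{\Phi_2(0)}{16\cdot45}=\frac{42}{9!},\qquad G_3=\frac{\Phi_3(0)}{64\cdot1575}=\frac{24024}{16!}.
\]
The sums over $\gamma$ define positive measures, so L\'evy's theorem allows $w$ to be replaced by $\mathbf 1_I$. Passing to $\langle\cdot\rangle_Q$ as in \S\ref{S43} gives (\ref{hko}).

For (\ref{ext}), the Cauchy--Riemann equations and (\ref{pos}) show that $X_\chi$ is strictly decreasing between consecutive zeros. So every relative minimum of $Z_\chi^{2k}$ is a zero. Computing the total variation of $Z_\chi^{2k}$ on $I$ gives
\[
\sum_{t^*\in I}Z_\chi(t^*)^{2k}=k\int_I|Z_\chi(t)|^{2k-1}|Z_\chi'(t)|\,dt+O\Big(\sum_{t\in\partial I}Z_\chi(t)^{2k}\Big).
\]
By (\ref{ls1}) the error has average $O(\LL^{k^2})$. Now (\ref{ext}) follows from Theorem \ref{T1} with $h=\frac12$.

\appendix
\section*{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
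Here we evaluate the Euler product $R(z)$ of (\ref{D}) at $z=0$, $\tau=0$. Put $x=1/p$. We then have $a(p^\nu)=d_{k+2}(p^\nu)$ and $e_p(0,\nu)=\nu+1$. For $\alpha\ge1$, (\ref{ep}) reduces to
\begin{equation}\label{A1}
(1-x)^2x^{-\alpha/2}e_p(\alpha,\nu)=
\begin{cases}(\nu-\alpha+1)(1-x)-2x,&\nu\ge\alpha-1,\\ x^2/(1-x),&\nu=\alpha-2,\\0,&\nu<\alpha-2.\end{cases}
\end{equation}
All the sums in (\ref{Dp}) follow by differentiating $\sum_\nu d_{k+2}(p^\nu)x^\nu=(1-x)^{-k-2}$.

The term $\alpha=0$ of the first line of (\ref{Dp}), and the second line, are respectively
\[
\frac{1+(k+1)x}{(1-x)^{k+3}}\qquad\text{and}\qquad\frac{x((k+1)x-1)}{(1-x)^{k+4}}+\frac{x-x^2-x^3}{(1-x)^4}.
\]
Their sum is
\[
\frac{1+(k-1)x}{(1-x)^{k+4}}+\frac{x-x^2-x^3}{(1-x)^4}.
\]

For $k=3$ we must add the terms with $\alpha\ge1$. The sum of (\ref{A1}) over these $\alpha$ is
\[
\tfrac12\nu(\nu+1)(1-x)-2x(\nu+1)+\frac{x^2}{1-x},
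\]
so they contribute $3x(1+x)/(1-x)^8$.

According to (\ref{D}), the local factor of $R$ is $(1-x)^8D_p$ for $k=2$, and $(1-x)^{13}D_p$ for $k=3$. These are
\[
(1-x)^4\Big(\frac{1+x}{(1-x)^2}+x-x^2-x^3\Big),\qquad(1-x)^9\Big(\frac{1+4x+x^2}{(1-x)^4}+x-x^2-x^3\Big).
\]
Since
\[
\sum_\nu d_2(p^\nu)^2x^\nu=\frac{1+x}{(1-x)^3},\qquad\sum_\nu d_3(p^\nu)^2x^\nu=\frac{1+4x+x^2}{(1-x)^5},
\]
they are the factors in (\ref{Rk}).

\end{document}
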